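\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sW}{\mathcal W}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title{K\"ahler manifolds with Stein canonical extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

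\begin{document}

\begin{abstract}
We prove that a compact K\"ahler manifold with a Stein canonical extension has nef tangent bundle, and that a projective manifold of any dimension with an affine canonical extension is rational homogeneous. The last step uses the theorem of Jiang and Li on convex rationally connected manifolds.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
A K\"ahler class on a compact manifold $M$, seen as an element of $H^1(M,\Omega_M)$, defines an exact sequence
$$0\to\sO_M\to V\to T_M\to 0.$$
The affine bundle $Z_M=\PP(V)\setminus\PP(T_M)$ is called a canonical extension of $M$. The following conjecture originates in the work of Greb and Wong \cite{GW20} and is formulated by H\"oring and Peternell in \cite[Conj.~1.1, 1.7]{HP22}.

\begin{conjecture}\label{conj}
Let $Z_M$ be a canonical extension of a compact K\"ahler manifold $M$.
\begin{enumerate}[(a)]
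\item If $Z_M$ is Stein, then $T_M$ is nef.
\item If $M$ is projective and the variety $Z_M$ is affine, then $M$ is rational homogeneous.
\end{enumerate}
\end{conjecture}

H\"oring and Peternell proved (b) for Fano threefolds \cite[Thm.~1.2]{HP22}. In arbitrary dimension, $T_M$ is big if $Z_M$ is affine \cite{GW20} and pseudoeffective if $Z_M$ is Stein \cite{HP21}. Part (a) is established in \cite{HP21,Mul22} for non-uniruled projective threefolds, and for projective surfaces other than unstable ruled surfaces over elliptic curves.

We prove the whole conjecture, under a weaker hypothesis. A complex manifold is \emph{weakly pseudoconvex} if it has a smooth plurisubharmonic exhaustion function.

\begin{theorem}\label{main}
For a compact K\"ahler manifold $M$ the following are equivalent:
\begin{enumerate}[(a)]
\item $Z_M$ is weakly pseudoconvex for some K\"ahler class;
\item $Z_M$ is Stein for every K\"ahler class;
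\item $T_M$ is nef.
\end{enumerate}
\end{theorem}

The new implication is (a)$\Rightarrow$(c). M\"uller \cite{Mul22} derived (c)$\Rightarrow$(b) from a weak form of the Campana--Peternell conjecture.

\begin{corollary}\label{cor}
A compact K\"ahler manifold $M$ is rational homogeneous in each of the following cases:
\begin{enumerate}[(a)]
\item $M$ is projective and some canonical extension is affine;
\item $\pi_1(M)$ is finite (for instance, $M$ is Fano) and some canonical extension is weakly pseudoconvex.
\end{enumerate}
\end{corollary}

Canonical extensions of rational homogeneous manifolds are affine \cite[Thm.~1.2]{HP21}. So a Stein canonical extension of a Fano manifold is affine, as predicted in \cite[Conj.~1.8]{HP22}.

Theorem \ref{main} and Corollary \ref{cor} rely on the following result from a recent preprint of Jiang and Li, which contains the Campana--Peternell conjecture. A rational curve $f:\PP^1\to M$ is \emph{free} if $f^*T_M$ is nef.

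\begin{theorem}[{\cite[Thm.~37.1]{JL26}}]\label{JL}
A rationally connected projective manifold on which all rational curves are free is rational homogeneous.
\end{theorem}

The body of the paper is the proof of the next statement, which is independent of Theorem \ref{JL}.

\begin{theorem}\label{structure}
Let $M$ be a compact K\"ahler manifold with a weakly pseudoconvex canonical extension.
\begin{enumerate}[(a)]
\item All rational curves on $M$ are free.
\item Every nef and big class in $H^{1,1}(M,\R)$ is K\"ahler.
\item A finite \'etale cover of $M$ admits a submersion onto a complex torus. Its fibres are rationally connected projective manifolds on which all rational curves are free.
\item If these fibres are homogeneous, then $T_M$ is nef.
\end{enumerate}
\end{theorem}

The del Pezzo threefold $V_5$ contains lines that are not free, so (a) gives a new proof of \cite[Thm.~1.3]{HP22}.

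\subsection{A general strategy}
For $M=V_5$, H\"oring and Peternell construct an antiflip which exhibits $Z_M$ as the complement of a subset of codimension two. In Section \ref{sec-first} we use holomorphic discs instead: any non-free rational curve gives rise to discs in $Z_M$ which go to infinity while their boundaries stay bounded. The rational quotient $M\to B$ is then a submersion.

Rational curves tell us nothing about $B$, or about the way the fibres are twisted over $B$. Here we use that $Z_M$, as a real manifold, is the cotangent bundle of $M$, so that a plurisubharmonic exhaustion can serve as a Hamiltonian. Along its flow, the number of negative eigenvalues of the complex Hessian of a generating function cannot decrease. Minimax theory produces a trajectory to which this applies, with no assumption on the growth or the fibrewise convexity of the exhaustion. The outcome is Theorem \ref{index}, which restricts functions with logarithmic poles on manifolds that are locally products $M\times Y$.

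In Section \ref{sec-nef} we apply this to potentials of K\"ahler currents and obtain Theorem \ref{structure}(b). Part (d) follows from (b) for a power $M^k$. In Section \ref{sec-base} we take for $Y$ the leaf space of the flat part of $T_B$, and find that $B$ is covered by a torus.

\subsection{Future directions}
We obtain the nefness of $T_M$ through the homogeneity of the fibres of $M\to B$. It would be interesting to separate the two.

\begin{problem}
Let $M$ be rationally connected and $Z_M$ Stein. Show that $T_M$ is nef and big without using Theorem \ref{JL}.
\end{problem}

\section{Notation and first results}\label{sec-first}

Manifolds are connected. Throughout, $(M,\omega)$ is a compact K\"ahler manifold of dimension $n$ and $Z_M$ is defined by $[\omega]$. The points of $\PP(E)$ are the lines in the fibres of $E^*$, and $\zeta_M=\sO_{\PP(T_M)}(1)$. If $Q$ is a Hermitian form or a real $(1,1)$-form, $\ind Q$ is the number of its negative eigenvalues. Note that $\ind(Q+Q')\le\ind Q+\ind Q'$.

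We identify a real covector with its $(1,0)$-part $\xi$. On a chart of $M$ with coordinates $x$ and $\omega=\ddb\kappa$, consider the functions
\begin{equation}\label{coord}
x,\qquad \eta=\xi-h\,\partial\kappa,\qquad h
\end{equation}
on $\sZ=T^*M\times\C$, where $h$ is the coordinate on $\C$. They form a holomorphic atlas which makes $\sZ$ the total space of $V^*$. The fibre $h=0$ is the holomorphic cotangent bundle, and the fibre $h=1$ is $Z_M$. (Rescaling the extension class does not change $Z_M$.) If $Z_M$ is weakly pseudoconvex, so are the induced canonical extensions of $M^k$ and of the finite \'etale covers of $M$.

The first lemma is a standard consequence of bend-and-break, cf.\ \cite[IV.2]{Kol96}.

\begin{lemma}\label{rigid}
Suppose that $M$ has a non-free rational curve. Then there is a map $\tilde f:\PP^1\to\PP(T_M)$ with $\deg\tilde f^*\zeta_M<0$ such that every nearby map with the same $1$-jet at $0$ has the form $w\mapsto\tilde f(w/(1+cw))$.
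\end{lemma}

\begin{proof}
A negative quotient of $T_M$ along a rational curve defines a $\zeta_M$-negative rational curve in $\PP(T_M)$. Choose one of minimal degree $\delta$ for a K\"ahler form $\omega'$ on $\PP(T_M)$, and an irreducible component $\mathcal H$ of $\Hom(\PP^1,\PP(T_M))$ containing it. Any limit cycle has a $\zeta_M$-negative component, so it is irreducible and reduced. Thus these curves form a compact family.

Only finitely many of them join two distinct points. Otherwise there are a $\PP^1$-bundle $q$ over a compact K\"ahler manifold and an evaluation map $e$, with image of dimension at least two, which contracts two disjoint sections. Their normal bundles are dual to each other, and both satisfy $-\delta^2c_1(N)=[q_*e^*(\omega')^2]$. This is impossible, because $q_*e^*(\omega')^2$ is a non-zero semipositive form.

Let $W'\to W$ be a resolution of the locus covered by the curves, and let $\tilde f\in\mathcal H$ be general. Its lift $f'$ to $W'$ is free, and the maps near $\tilde f$ are the images of the maps near $f'$. Choose the coordinate $w$ such that $\tilde f(0)\ne\tilde f(\infty)$ and $W'\to W$ is an isomorphism over $\tilde f(0)$. The splitting type of $T_{W'}$ is constant near $f'$, so evaluation at $0$ and $\infty$ has constant rank there, with fibres of dimension $h^0(f'^*T_{W'}(-2))$. By the previous paragraph this number is one. Hence the space of maps with the $1$-jet of $f'$ has a one-dimensional tangent space, and it coincides locally with the curve of reparametrisations.
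\end{proof}

\begin{theorem}\label{free}
If $Z_M$ is weakly pseudoconvex, all rational curves on $M$ are free.
\end{theorem}

\begin{proof}
Suppose not. Let $\tilde f$ be as in Lemma \ref{rigid} and let $f$ be its projection to $M$. Then $\tilde f$ corresponds to a subbundle $\sO(m)\subset f^*\Omega_M$ with $m\ge1$. Let $\eta^\circ$ be a section of $\sO(m)$ with divisor $m\cdot0$, and set
$$G^\circ=(f,\eta^\circ,0):\PP^1\to\sZ,\qquad K=(m+2)n+1.$$
We fix coordinates \eqref{coord} over a chart centred at $f(0)$, and $r>0$ such that the chart contains $f(\{|w|\le2r\})$.

\smallskip
\emph{Step 1. Deformations with a pole.}
Take small neighbourhoods of the graph of $(G^\circ,0)$ in $\{|w|<2r\}\times\C^{2n+1}\times\C^{mn}$ and in $\{r<|w|\le\infty\}\times\sZ\times\C^{mn}$. Denote the points of $\C^{mn}$ by $(g_{-1},\dots,g_{-m})$, and glue the two neighbourhoods by
$$x\mapsto x+\sum_{j=1}^m g_{-j}w^{-j},$$
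the other coordinates being unchanged. In the resulting manifold the graph is a smooth rational curve. Its normal bundle is an extension of $\sO^{mn}$ by $(G^\circ)^*T_\sZ$, so it has rank $K$ and degree zero. Its deformation space therefore has an irreducible component $(\sW,o)$ of dimension at least $K$, which we take with the reduced structure.

A point of $\sW$ gives a map $G:\{r<|w|\le\infty\}\to\sZ$ along which $h$ is constant. For $|w|<2r$ we have $G=(g,\eta,h)$, where
$$g(w)=\sum_{k\ge-m}g_kw^k,\qquad \eta(w)=\sum_{k\ge0}\eta_kw^k.$$
The coefficients $g_k,\eta_k$ are holomorphic maps $\sW\to\C^n$.

\smallskip
\emph{Step 2. On any manifold mapping holomorphically to $\sW$ there is a smooth $1$-form $\theta$ with}
\begin{equation}\label{iso}
\sum_{k=0}^{m+1}d\eta_k\wedge dg_{1-k}=dh\wedge\theta.
\end{equation}
Here summation over the $n$ components is understood. By \eqref{coord}, the $2$-form $\Omega=d\eta\wedge dx+dh\wedge\partial\kappa$ is globally defined on $\sZ$. Let $\Omega_w$ be its pull-back by $G\mapsto G(w)$. As $d\eta\wedge dx$ is holomorphic and $h$ is independent of $w$, the derivative $\partial\Omega_w/\partial\bar w$ is the product of $dh$ with a smooth $1$-form. The form $dw/w^2$ is holomorphic at $\infty$. So by Stokes' formula, the integral of $\Omega_w\,dw/w^2$ over $|w|=3r/2$ is also such a product. Computing this integral in our chart gives \eqref{iso}.

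\smallskip
\emph{Step 3. Rescaling.}
We use the familiar principle that an isotropic variety specialises to an isotropic cone. Set $e_k=\min(k,m)$, and introduce a parameter $t$ and $2K-1$ new variables by
$$h=t^m\hat h,\qquad \eta_k=t^{m-e_k}\hat\eta_k,\qquad g_{1-k}=t^{e_k}\hat g_{1-k}\qquad(0\le k\le m+1).$$
Let $\sW'\subset\sW\times\C\times\C^{2K-1}$ be the closure of the set of solutions with $t\ne0$. Every function rescaled by a positive power of $t$ vanishes at $o$. So the curve in $\sW'$ over $o$ has a limit point $o'$ for $t\to0$, at which the corresponding new variables are zero. Let $E$ be an irreducible component of the germ of $\sW'\cap\{t=0\}$ at $o'$. Then $\dim E\ge K$.

The map $(\hat h,\hat\eta,\hat g):E\to\C^{2K-1}$ is finite at $o'$. Indeed, a point of $E$ defines a holomorphic map $(g,\eta):\PP^1\to T^*M$ with $g(0)=f(0)$, such that $\eta$ has divisor $m\cdot0$. On the fibre through $o'$ the values of $g_1,\eta_m,\eta_{m+1}$ are fixed, so the induced map to $\PP(T_M)$ has the $1$-jet of $\tilde f$. By Lemma \ref{rigid}, we have $(g,\eta)(w)=(f,\lambda\eta^\circ)(w/(1+cw))$ for some $\lambda$ and $c$. Then $\eta_m=\lambda\eta^\circ_m$ and $\eta_{m+1}=\lambda(\eta^\circ_{m+1}-mc\,\eta^\circ_m)$, whence $\lambda=1$ and $c=0$.

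On a resolution of $\sW'$ consider the form
$$\sigma=\sum_{k=0}^{m+1}d\hat\eta_k\wedge d\hat g_{1-k}-d\hat h\wedge\theta.$$
By \eqref{iso} we have $\sigma\wedge dt=0$. At a general point of a divisor dominating $E$, the function $t$ is a power of a local equation $s$. Thus $\sigma\wedge ds=0$, and $\sigma$ restricts to zero on this divisor. If $\hat h$ vanished on $E$, the image of $E$ in the symplectic space $\C^{2K-2}$ would be isotropic of dimension at least $K$. Hence $\hat h\not\equiv0$ on $E$.

\smallskip
\emph{Step 4. Conclusion.}
Choose a point of $E$ close to $o'$ with $\hat h\ne0$, and a sequence of points of $\sW'$ with $t\ne0$ converging to it. For $|w|\ge|t|$ the polar part of $g$ is bounded by the small number $\sum_{j=1}^m|\hat g_{-j}|$. So $g$ stays in the chart for $|t|\le|w|\le3r/2$, and $G$ extends to the disc $\{|t|\le|w|\le\infty\}$. Dividing by $h$ in the vector bundle $\sZ$, we obtain a sequence of holomorphic discs in $Z_M$.

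On $|w|=|t|$ we have $\eta(w)=O(|t|^m)=O(|h|)$, so the boundaries lie in a fixed compact set. The values at $w=\infty$ leave every compact set, since $h\to0$ while $G(\infty)$ stays close to the non-zero vector $G^\circ(\infty)$. This contradicts the maximum principle for a plurisubharmonic exhaustion.
\end{proof}

The next statement is analogous to the smoothness of contractions in \cite{DPS94} and \cite[Lemma 36.1]{JL26}.

\begin{proposition}\label{quotient}
If all rational curves on $M$ are free, there is a submersion $\pi:M\to B$ onto a compact K\"ahler manifold without rational curves, whose fibres are projective and rationally connected. All rational curves on a fibre are free in that fibre.
\end{proposition}

\begin{proof}
A chain is a tuple $c=(f_1,\dots,f_k)$ of possibly constant maps $\PP^1\to M$ with $f_i(\infty)=f_{i+1}(0)$. By freeness, chains are parametrised by countably many manifolds, on which the end point maps $s(c)=f_1(0)$ and $t(c)=f_k(\infty)$ are submersions.

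Let $r$ be the dimension of the general fibre of the rational quotient \cite{Cam81,Cam04}, and let $R\subset M\times M$ be the closure of the set of pairs lying in one general fibre. Every chain deforms to one that starts at a very general point, so its pair of end points lies in $R$. Conversely, the pairs joined by chains of degree at most a given number form a closed analytic set, by compactness of the cycle space. By Baire's theorem one of these sets contains $R$. So $R$ is the relation of being joined by a chain, and its classes are compact analytic sets of dimension at least $r$.

For a chain $c$ put $E_c=dt(\ker ds)\subset T_{M,t(c)}$. Its dimension is the rank of $(s,t)$ minus $n$, so it is at most $r$ and does not change if $c$ is reversed. By Sard's theorem, every $y\in M$ is the end point of a chain $c$ with $\dim E_c=r$. Let $c'$ be any chain ending at $y$, and let $c''$ run through $c$, then backwards through $c'$, then through $c'$. Then $E_{c''}\supset E_c+E_{c'}$, so $E_{c'}\subset E_c$. Hence the spaces $E_c$ of dimension $r$ form a holomorphic subbundle of $T_M$, to which all rational curves are tangent. It is integrable: near such a chain $c$, the map $t$ sends the fibres of $s$ onto integral manifolds. Its leaves are therefore the classes of $R$.

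The leaves are compact K\"ahler and rationally chain connected, hence projective \cite{Cam81}, rationally connected and simply connected. By Reeb stability they are the fibres of a submersion $\pi:M\to B$, and $\pi_*\omega^{r+1}$ is a K\"ahler form on $B$. Given a map $\PP^1\to B$, the K\"ahler manifold $M\times_B\PP^1$ has no holomorphic $2$-forms. So it is projective and has a section \cite{GHS03}. As $\pi$ contracts all rational curves, the map $\PP^1\to B$ is constant.

Finally, a fibre $F$ has trivial normal bundle. So for $f:\PP^1\to F$ the group $H^1(f^*T_F(-1))$ injects into $H^1(f^*T_M(-1))=0$.
\end{proof}

\section{Plurisubharmonic Hamiltonians}\label{sec-ham}

In this section we work with the following data. Let $\tilde M\to M$ be a Galois covering whose group $\Gamma$ acts holomorphically on a complex manifold $Y$, and set
$$p:X=(\tilde M\times Y)/\Gamma\to M.$$
The images of the sets $\tilde M\times\{y\}$ are called leaves. Restricting covectors to the leaves defines a map $\res:T^*X\to T^*M$. Let $\gamma_Y$ be a $\Gamma$-invariant closed real $(1,1)$-form on $Y$, and put
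$$\gamma=-p^*\omega+\gamma_Y.$$
Finally, let $D\subset X$ be a compact complex submanifold of dimension $d\ge1$ on which $\gamma$ is negative definite.

\begin{theorem}\label{index}
Let $\Phi:X\to[-\infty,\infty)$ be continuous, smooth where it is finite, and zero outside a compact set. Suppose that
\begin{enumerate}[(i)]
\item $\Phi\le a\log\dist(\cdot,D)+C$ near $D$, for some constants $a>0$ and $C$;
\item $\Phi$ is finite at some point of a leaf that meets $D$.
\end{enumerate}
If $Z_M$ is weakly pseudoconvex, then $\res(d\Phi)$ is unbounded on the set of points where $\Phi$ is finite and $\ind(\gamma+\ddb\Phi)\ge d$.
\end{theorem}

\subsection{Generating functions}
We recall some facts from the theory of Chaperon, Sikorav and Viterbo \cite{Sik87,Vit92,The99}. Let $\Psi,\Phi$ be smooth functions on a closed real manifold $X'$, and let $H$ be a compactly supported function on $T^*X'$ with Hamiltonian flow $\phi_t$.

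\smallskip
(G1) There is a smooth family of functions $S_t(x,e)$ on $X'\times\R^l$, $0\le t\le1$, quadratic at infinity, with the following properties. Zero is a regular value of $\partial_eS_t$. The map $(x,e)\mapsto(x,d_xS_t)$ is a diffeomorphism from $\Sigma_t=\{\partial_eS_t=0\}$ onto $\phi_t(\operatorname{graph}d\Psi)$. On $\Sigma_t$ we have
\begin{equation}\label{HJ}
\partial_tS_t+H(x,d_xS_t)=0.
\end{equation}
Up to a fibre-preserving diffeomorphism, $S_0=\Psi(x)+q(e)$ for a non-degenerate quadratic form $q$, whose index we call $\iota$. If $H$ depends smoothly on a parameter in $[0,1]$, the family can be chosen to do so as well.

The critical points of $S_1-\Phi$ thus correspond to the trajectories $(x_t,\xi_t)_{0\le t\le1}$ from the graph of $d\Psi$ to the graph of $d\Phi$. By \eqref{HJ} the critical value is
\begin{equation}\label{action}
\Psi(x_0)-\Phi(x_1)+\int_0^1\big(\langle\xi_t,\dot x_t\rangle-H\big)\,dt.
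\end{equation}

(G2) Let $c(S_1-\Phi)$ be the minimax value of the generator of the homology in degree $\iota$ of $X'\times\R^l$ relative to a very low sublevel set. It is attained at a critical point where the real Hessian has at most $\iota$ negative eigenvalues. (For a Morse function the index is $\iota$, and the general case follows by approximation.)

\smallskip
(G3) Let $H'$ be another compactly supported Hamiltonian with $H\ge H'-C$. Suppose that $\partial_t\Psi_t+H'(x,d\Psi_t)=0$ has a smooth solution for $0\le t\le1$ with $\Psi_0=\Psi$. Then we can choose $S_t$ such that
$$c(S_1-\Phi)\le\min(\Psi_1-\Phi)+C.$$

This is the monotonicity of minimax values \cite[\S4]{Vit92}, and we recall the reason. Take families $S^s_t$ for the Hamiltonians $(1-s)H'+sH$. At a critical point of $S^s_1-\Phi$, the derivative $\partial_sS^s_1$ is the integral of $H'-H$ along the trajectory. So $c(S^s_1-\Phi)$ increases by at most $C$ as $s$ goes from $0$ to $1$. The functions $S^0_t-\Psi_t+\Psi_1-\Phi$ all have the same critical values. By Sard's theorem their minimax value is independent of $t$, and for $t=0$ it is $\min(\Psi_1-\Phi)$.

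\subsection{The complex Hessian along a trajectory}
Suppose now that $X'$ has an open subset in common with $X$. On this subset choose local holomorphic coordinates $z$ and write $\gamma=-\ddb\kappa$. At a point $(x,e)\in\Sigma_t$ we define a Hermitian form on $T_{X,x}\oplus\C^l$ by
$$Q_t(v)=v\bar v\,(S_t-\kappa),\qquad v=\sum a_j\frac{\partial}{\partial z_j}+\sum b_\mu\frac{\partial}{\partial e_\mu},\quad a_j,b_\mu\in\C.$$
It does not depend on $z$ or $\kappa$. Since $\partial_eS_t=0$ at the point, its index is invariant under fibre-preserving diffeomorphisms. A trajectory starting on the graph of $d\Psi$ determines a point of $\Sigma_t$ for every $t$, and hence a family of forms $Q_t$.

\begin{lemma}\label{mono}
If $H$ is a plurisubharmonic function of $(z,\xi-\partial\kappa)$ near the trajectory, then $\ind Q_t$ is non-decreasing in $t$.
\end{lemma}

\begin{proof}
The statement is local in $t$. Replacing $S_t$ by $S_t-\kappa$ and translating $\xi$, we may assume that $\kappa=0$ and that $H$ is plurisubharmonic in $w=(z,\xi)$. Put $F=(z,S_z)$. As zero is a regular value of $\partial_eS_t$, equation \eqref{HJ} gives smooth real functions $A_\mu(t,z,e)$ with
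\begin{equation}\label{HJ2}
\partial_tS+H\circ F+\sum A_\mu S_{e_\mu}=0.
\end{equation}
Consider the vector field
$$\mathcal D=\partial_t+\sum\big(H_{\xi_j}\partial_{z_j}+H_{\bar\xi_j}\partial_{\bar z_j}\big)+\sum A_\mu\partial_{e_\mu}.$$
Differentiating \eqref{HJ2} once shows that $\mathcal DS_{e_\mu}=0$ and $\mathcal DS_{z_j}=-H_{z_j}$ on $\Sigma_t$. So the points corresponding to our trajectory form an integral curve of $\mathcal D$.

Now apply $v\bar v$ to \eqref{HJ2}, with $v$ constant. We have $\bar vF=(0,\bar vS_z)$ and $v\bar vF=(0,\partial_z(v\bar vS))$. Writing $L$ for the Levi form of $H$, we find on $\Sigma_t$
$$\mathcal D(v\bar vS)+2\operatorname{Re}\big((B_tv)\bar vS\big)+L(vF)+L(\bar vF)=0,$$
where
$$B_tv=\sum_{j,\alpha}H_{\xi_jw_\alpha}\,(vF_\alpha)\,\partial_{z_j}+\sum_\mu(vA_\mu)\,\partial_{e_\mu}$$
is complex linear in $v$. For any solution of the linear equation $\dot v_t=B_tv_t$ along the integral curve we obtain
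$$\frac{d}{dt}Q_t(v_t)=-L(v_tF)-L(\bar v_tF)\le0.$$
So this equation carries negative definite subspaces to negative definite subspaces.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
Suppose that $\res(d\Phi)$ is bounded on the set in the statement, which we call $X_{\ge d}$. Let $u$ be a smooth plurisubharmonic exhaustion of $Z_M=T^*M$.

\smallskip
\emph{Step 1. The initial functions.}
Choose a smooth function $\varrho\ge0$ on $X$ which vanishes exactly on $D$, equals $\dist(\cdot,D)^2$ near $D$ and equals $1$ outside a compact set. For $0<\tau\le1$ put
$$\Psi^\tau=\eps\log\frac{\varrho+\tau}{1+\tau}.$$
In local coordinates $(z',z'')$ with $D=\{z''=0\}$, the first and second derivatives of $\varrho$ with respect to $z',\bar z'$ are $O(\varrho)$. So those of $\Psi^\tau$ are $O(\eps)$, uniformly in $\tau$. Since $\gamma|_D<0$, we can fix $\eps\in(0,a/2]$ and a neighbourhood $U$ of $D$ such that
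\begin{equation}\label{well}
\ind(\gamma+\ddb\Psi^\tau)\ge d\quad\text{on $U$, for all }\tau.
\end{equation}
By (i) there is a constant $C_0\ge0$ such that
\begin{equation}\label{lower}
\Psi^\tau-\Phi\ge-C_0\quad\text{on $X$, for all }\tau.
\end{equation}

\emph{Step 2. The Hamiltonian.}
Choose $c_0$ such that $u\circ\res<c_0$ on the zero section, on the graph of $d\Phi$ over $X_{\ge d}$, and on the graphs of all $d\Psi^\tau$ over $X\setminus U$. By (ii) there is a compactly supported real vector field $\mathbf v$, tangent to the leaves, whose flow $\psi_t$ satisfies $\Phi(\psi_1(x_*))>-\infty$ for some $x_*\in D$. The function $H'=\langle\xi,\mathbf v\rangle$ is bounded by a multiple of $|\res\xi|$. As $u$ is an exhaustion, there is a smooth convex function $\chi\ge0$, vanishing exactly on $(-\infty,c_0]$, such that
$$H:=\chi\circ u\circ\res\ \ge\ H'-C_1$$
for some $C_1\ge0$. By \eqref{coord}, $H$ satisfies the hypothesis of Lemma \ref{mono}. Its flow is complete: on $T^*\tilde M\times T^*Y$ it is the product of the identity of $T^*Y$ with the lifted flow of the proper function $\chi\circ u$.

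We now fix $\tau$ so small that
$$\eps\log\tau-\Phi(\psi_1(x_*))+C_1<-C_0,$$
and write $\Psi=\Psi^\tau$. The non-constant trajectories of $H$ and $H'$ starting on the graph of $d\Psi$ stay in a compact set for $0\le t\le1$. Multiply $H$ and $H'$ by the same compactly supported function, with values in $[0,1]$ and equal to $1$ near this set. This preserves $H\ge H'-C_1$ and all trajectories starting on the graph of $d\Psi$. All our data are now supported over a compact domain in $X$ with smooth boundary. We extend them by zero to its double $X'$. If $X$ is compact, we take $X'=X$.

\smallskip
\emph{Step 3. A trajectory.}
Let $\Phi_j=\chi_j\circ\Phi$, where $\chi_j$ is smooth, non-decreasing, constant near $-\infty$ and equal to the identity on $[-j,\infty)$. We apply (G3) with $\Psi_t=\Psi\circ\psi_t^{-1}$. Evaluating $\Psi_1-\Phi_j$ at $\psi_1(x_*)$ gives, for large $j$,
\begin{equation}\label{upper}
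c(S_1-\Phi_j)<-C_0.
\end{equation}
Let $(x_t,\xi_t)$ be the trajectory of the critical point given by (G2). In \eqref{action}, both $\Psi(x_0)$ and the integral are bounded independently of $j$. So \eqref{upper} bounds $\Phi_j(x_1)$ from below independently of $j$. We fix $j$ so large that $\Phi_j=\Phi$ near $x_1$.

The function $H\ge0$ is constant along the trajectory. If it were zero, the trajectory would be constant and the critical value would be $\Psi(x_1)-\Phi(x_1)$. This is excluded by \eqref{lower} and \eqref{upper}. Hence $u\circ\res>c_0$ at both ends, so that $x_0\in U$ and $x_1\notin X_{\ge d}$.

\smallskip
\emph{Step 4. Conclusion.}
By (G1) and \eqref{well} we have $\ind Q_0\ge\iota+d$. On the other hand,
$$Q_1(v)=v\bar v(S_1-\Phi)+v\bar v(\Phi-\kappa).$$
The first term is a restriction of the Hermitian extension of the real Hessian of $S_1-\Phi$, so its index is at most $\iota$. The second has index at most $d-1$, since $x_1\notin X_{\ge d}$. Thus $\ind Q_1<\ind Q_0$, contradicting Lemma \ref{mono}.
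\end{proof}

\section{Nef and big classes}\label{sec-nef}

\begin{theorem}\label{nefbig}
If $Z_M$ is weakly pseudoconvex, every nef and big class on $M$ is K\"ahler.
\end{theorem}

The proof needs a variant of Demailly's construction of $q$-convex functions from subharmonic ones \cite{Dem90}.

\begin{lemma}\label{qpos}
Let $P\subsetneq M$ be an analytic set of dimension $d\ge1$, let $g$ be a K\"ahler form and $\sigma$ a closed real $(1,1)$-form. Suppose that $\int_A\sigma\wedge g^{d-1}>0$ for every $d$-dimensional component $A$ of $P$. Then there is a function $w\in C^\infty(M)$ such that $\sigma+\ddb w$ has at least $n-d+1$ positive eigenvalues at every point of $P$.
\end{lemma}

\begin{proof}
Set $P_0=P$. Let $P_1$ be the union of the singular locus of $P$ and its components of dimension less than $d$, and let $P_{j+1}$ be the singular locus of $P_j$ for $j\ge1$. Let $\theta_j$ be obtained by patching, with a partition of unity, the functions $\sum|f_i|^2$ given by local generators of the ideal of $P_j$. Along $P_j$ the form $\ddb\theta_j$ is semipositive, and at smooth points its kernel is the tangent space. Take $w_1=\sum_{j\ge1}C_j\theta_j$ with $C_1\gg C_2\gg\dots\gg0$. As $\dim P_1<d$, the form $\sigma_1=\sigma+\ddb w_1$ has positive $g$-trace on every $d$-dimensional subspace of $T_M$ near $P_1$.

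Let $A$ be a $d$-dimensional component and $A^\circ=A\setminus P_1$, with the metric $g$ and the Laplacian $\Delta=\operatorname{tr}_g\ddb$. The trace $f$ of $\sigma_1|_{A^\circ}$ is positive outside a compact set $K\subset A^\circ$, and $\int_{A^\circ}f>0$. We claim that $f+\Delta\psi>0$ for some $\psi\in C_c^\infty(A^\circ)$.

Suppose not, and let $K\subset U\Subset A^\circ$ with $U$ open and connected. By Hahn--Banach there is a probability measure $\mu$ on $\overline U$ with $\int f\,d\mu\le0$ and $\int\Delta\psi\,d\mu=0$ for all $\psi\in C_c^\infty(U)$. On $U$ it has a harmonic density $h\ge0$. Since $f>0$ outside $K$, we have $h\not\equiv0$ and $\int_Ufh\le0$. Normalise $h$ at a fixed point and let $U$ exhaust $A^\circ$. Harnack's inequality and Fatou's lemma give a harmonic function $h>0$ on $A^\circ$ with $\int fh\le0$.

Integration by parts gives $\int\chi^2|d\log h|^2\le4\int|d\chi|^2$ for $\chi\in C_c^\infty(A^\circ)$. As $A\setminus A^\circ$ is analytic, the usual $\log\log$ cut-off functions on a resolution of $A$ tend to $1$ while the right-hand side tends to $0$. So $h$ is constant, contradicting $\int f>0$. This proves the claim.

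Extend each of these functions $\psi$ to $M$, with support disjoint from $P_1$ and from the other components, and add them to $w_1$. The resulting form has positive trace on all $d$-planes near $P_1$, hence at least $n-d+1$ positive eigenvalues there. At the other points of $P$ it is positive on some tangent vector of $P$. Adding a large multiple of $\theta_0$ provides $n-d$ further positive directions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nefbig}]
Let $\alpha=[\theta]$ be nef and big but not K\"ahler. Let $P$ be its null locus, the union of all positive-dimensional subvarieties $A$ with $\alpha^{\dim A}\cdot A=0$. By \cite[Thm.~1.1]{CT15} and \cite[Thm.~3.17]{Bou04}, $P$ is a non-empty proper analytic set, and there is a function $\varphi$, smooth on $M\setminus P$ and with analytic singularities along $P$, such that $\theta+\ddb\varphi\ge2\eps\omega$ for some $\eps>0$.

Put $d=\dim P\ge1$ and let $A$ be a $d$-dimensional component. Then $\alpha^d\cdot A=0$: otherwise the same theorem, applied to a resolution of $A$, would show that a general point of $A$ is not in the null locus. Let $j\le d-1$ be maximal with $\alpha^j\omega^{d-j}\cdot A>0$. For $s\to0^+$, the number $\omega(\alpha+s\omega)^{d-1}\cdot A$ has exact order $s^{d-1-j}$, whereas $\alpha(\alpha+s\omega)^{d-1}\cdot A=O(s^{d-j})$. So Lemma \ref{qpos} applies to $\sigma=\eps\omega-\theta$ and a K\"ahler form $g\in\alpha+s[\omega]$, with $s$ small. The function $\Phi_0=(\varphi+w)/\eps$ satisfies $\ddb\Phi_0-\omega\ge(\sigma+\ddb w)/\eps$, and therefore
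\begin{equation}\label{nearP}
\ind(\ddb\Phi_0-\omega)\le d-1\quad\text{near }P.
\end{equation}

Let $\nu:Y\to A$ be a K\"ahler resolution of one such component. The class $\nu^*[\omega]$ is big, so there are a K\"ahler form $\omega_Y$ and a function $\vartheta$ with analytic singularities such that $\nu^*\omega+\ddb\vartheta\ge\omega_Y$. We apply Theorem \ref{index} to
$$X=M\times Y,\quad\gamma_Y=\nu^*\omega-\omega_Y,\quad D=\operatorname{graph}\nu,\quad\Phi(x,y)=\Phi_0(x)+\vartheta(y).$$
We have $\gamma|_D=-\omega_Y$, and conditions (i) and (ii) hold. As $\gamma_Y+\ddb\vartheta\ge0$, it follows from \eqref{nearP} that $\ind(\gamma+\ddb\Phi)<d$ whenever $x$ lies in a fixed neighbourhood of $P$. Outside this neighbourhood $\res(d\Phi)=d\Phi_0$ is bounded, a contradiction.
\end{proof}

We combine this with a version of Viehweg's fibre product trick.

\begin{proposition}\label{flat}
Let $\pi:M\to B$ be a submersion onto a complex torus, with rational homogeneous fibres. If $Z_M$ is weakly pseudoconvex, then $T_M$ is nef.
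\end{proposition}

\begin{proof}
We may assume that $0<\dim B<n$. The fibre $F$ is rigid, so $\pi$ is a fibre bundle. Its structure group $\operatorname{Aut}(F)$ has finitely many components and semisimple identity component. The line bundle $L=-K_{M/B}$ is relatively very ample, and the vector bundle $W=\pi_*L$ has $c_1(W)=0$. Let $k$ be its rank.

We claim that $L$ is nef. Otherwise, for a K\"ahler class $\beta$ on $B$, there is a $t>0$ such that $a=c_1(L)+t\pi^*\beta$ is nef but not K\"ahler. Let $p_i:M^k\to M$ be the projections, and let $\delta:M^k\to B^{k-1}$ have components $\pi p_i-\pi p_k$. With a K\"ahler class $\beta'$ on $B^{k-1}$, form the nef class
$$\alpha=\sum p_i^*a+\delta^*\beta'.$$
It restricts to $ka$ on the diagonal, so it is not K\"ahler.

The fibre $X_0=\delta^{-1}(0)$ is the $k$-fold fibre product of $M$ over $B$. On $X_0$, the evaluation map from the pull-back of $W$ to $\bigoplus p_i^*L$ is generically bijective. Its determinant shows that $\sum p_i^*c_1(L)$ is pseudoeffective on $X_0$. This class becomes K\"ahler after adding a large multiple of $\beta$, so it becomes big after adding any positive multiple. Hence $\sum p_i^*a$ is nef and big on $X_0$, and
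$$\alpha^{kn}\ge\Big(\sum p_i^*a\Big)^{\dim X_0}\cdot(\delta^*\beta')^{(k-1)\dim B}>0.$$
So $\alpha$ is big \cite{DP04}. This contradicts Theorem \ref{nefbig} for $M^k$ and proves the claim.

Now $c_1(L)+t\pi^*\beta$ is K\"ahler for all $t>0$. Berndtsson's theorem on the positivity of direct images \cite[Thm.~1.2]{Ber09}, applied locally on $B$, gives metrics on $W=\pi_*(K_{M/B}+2L)$ with curvature at least $-2t$ times a fixed K\"ahler form. Thus $W$ is nef. Since $c_1(W)=0$, so are $W^*$ and $\End W$. As $\operatorname{Aut}(F)$ is reductive, $\pi_*T_{M/B}$ is a direct summand of $\End W$, and $T_{M/B}$ is a quotient of its pull-back. So $T_M$ is an extension of a trivial bundle by a nef bundle, and is nef \cite{DPS94}.
\end{proof}

\section{The base of the rational quotient}\label{sec-base}

\begin{theorem}\label{base}
Let $\pi:M\to B$ be a submersion with connected fibres onto a compact K\"ahler manifold with $K_B$ pseudoeffective. If $Z_M$ is weakly pseudoconvex, then $B$ is a finite \'etale quotient of a torus.
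\end{theorem}

\subsection{Decomposition of $T_B$}
We start as in the treatment of non-uniruled projective manifolds in \cite{HP21}. Fix a K\"ahler form on $B$. We use three results.
\begin{itemize}
\item Torsion-free quotients of $\Omega_B$ have pseudoeffective determinant \cite[Thm.~1.4]{CP25}. So a saturated subsheaf of $T_B$ has degree at most zero, with equality only if its first Chern class vanishes.
\item A saturated subsheaf of $T_B$ with $c_1=0$ is an integrable subbundle and a direct summand \cite[Thm.~5.2]{LPT18}.
\item A vector bundle all of whose non-zero subsheaves have negative degree has a Hermitian metric with negative definite mean curvature \cite[Thm.~1.4]{LZZ21}.
\end{itemize}
Splitting off stable subsheaves of degree zero one at a time, we obtain $T_B=F\oplus G$. Here $F$ is polystable of degree zero, and $G$ carries a metric of negative mean curvature. We give $F$ a metric of mean curvature zero \cite{UY86}. Let $\fh\subset\End F$ be the bundle of complexified holonomy algebras of its Chern connection. It is stable under taking adjoints. Let $F_0\subset F$ be the subbundle annihilated by $\fh$, and $F_1$ its orthogonal complement. Both are parallel, hence holomorphic. Thus
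$$T_B=F_0\oplus N,\qquad N=F_1\oplus G,$$
where $F_0$ is Hermitian flat and integrable. We regard $\fh$ as a subbundle of $\End F_1$.

\begin{lemma}\label{holonomy}
If $v\in F_{1,b}$ is orthogonal to $\fh_bv$, then $v=0$.
\end{lemma}

\begin{proof}
Consider Cartan's first prolongation
$$\fh^{(1)}=\{A\in F_1^*\otimes\fh\ :\ A(u)u'=A(u')u\text{ for all }u,u'\},$$
and let $\fh'\subset\fh$ be the parallel subbundle spanned by the values $A(u)$. We first show that $\fh'=\fh$.

The curvature $\Theta$ of $F_1$ defines a class in $H^1(B,\Omega_B\otimes\fh)$. The Atiyah class of $T_B$ is the direct sum of those of $F_0$, $F_1$ and $G$. By the symmetry of the K\"ahler curvature tensor, it lies in $H^1(B,S^2\Omega_B\otimes T_B)$. Now kernels and images of parallel maps are holomorphic direct summands. So $[\Theta]$ lies in $H^1(B,F_1^*\otimes\fh)$, is killed by the antisymmetrisation $F_1^*\otimes\fh\to\bigwedge^2F_1^*\otimes F_1$, and therefore lies in $H^1(B,\fh^{(1)})$. It follows that the component of $\Theta$ orthogonal to $\fh'$ is $\bar\partial$-exact. This component is primitive, and closed by the Bianchi identity, so the K\"ahler identities show that it is harmonic. Hence it is zero, and $\fh'=\fh$ by the Ambrose--Singer theorem.

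We now work at the point $b$. For $T\in\fh$ we have $|Tv|^2-|T^*v|^2=\langle[T^*,T]v,v\rangle=0$. So the stabiliser $\mathfrak s\subset\fh$ of $v$ is stable under taking adjoints. Put $\mathfrak a=\{A(v):A\in\fh^{(1)}\}$. The image of $A(v)$ lies in $\fh v$, which is orthogonal to $v$. Thus $A(v)^*v=0$, and $\mathfrak a\subset\mathfrak s$.

The algebra $\fh$ acts on $\fh^{(1)}$ by $(T\cdot A)(u)=[T,A(u)]-A(Tu)$. This shows that $\mathfrak a$ is an ideal of $\mathfrak s$, and that
$$0=(T\cdot A)(v)v=-2A(v)Tv.$$
So $A(v)$ kills $\fh v$, and all elements of $\mathfrak a$ have square zero. For $T\in\mathfrak a$, the self-adjoint element $[T^*,T]\in\mathfrak a$ must then vanish. So $T$ is normal and nilpotent, that is, $T=0$. Hence $A(u)v=A(v)u=0$ for all $A$ and $u$, which gives $\fh v=0$. By the definition of $F_1$ we get $v=0$.
\end{proof}

\begin{proposition}\label{finsler}
Suppose that $N$ has rank $s\ge1$. Then there is a smooth function $\rho>0$ on the complement of the zero section of $N$, with $\rho(\lambda v)=|\lambda|^2\rho(v)$, such that the form $\ddb\log\rho$ on $\PP(N^*)$ has at least $s$ positive eigenvalues at every point.
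\end{proposition}

\begin{proof}
The Chern connection of $N$ splits the tangent space of $\PP(N^*)$ at $[v]$ into a vertical and a horizontal part. In this splitting, $\ddb\log|v|^2$ is the direct sum of the Fubini--Study form, of rank $s-1$, and of
$$R_v=-\langle i\Theta_Nv,v\rangle/|v|^2.$$
The trace of $R_v$ is zero for $v\in F_1$ and positive otherwise. So $R_v$ has a positive eigenvalue outside the compact set $\Sigma=\{R_v=0\}\subset\PP(F_1^*)$.

Write $\Delta^h\psi$ for the trace of $\ddb\psi$ on the horizontal space. We construct a function $\psi$ with $\Delta^h\psi>0$ on $\Sigma$. Let $\mathcal E$ be the bundle of real polynomials of bidegree $(2,2)$ on $F_1$. A section $e$ of $\mathcal E$ defines the function $\psi_e=e(v)/|v|^4$ on $\PP(F_1^*)$. Since $F_1$ has mean curvature zero, a computation in a normal frame gives $\Delta^h\psi_e=\psi_{\Delta e}$, where $\Delta$ is a positive constant times $-\nabla^*\nabla$.

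Let $e$ be the section with $\psi_e=|R_v|^2$, and write $e=e_0-\Delta e_1$ with $e_0$ parallel. The section $e_0$ is the mean value of $e$ over the closure of the holonomy bundle. So $\psi_{e_0}\ge0$, and $\psi_{e_0}([v])=0$ only if $R$ vanishes at all parallel translates of $v$. By Ambrose--Singer, $v$ would then be orthogonal to $\fh v$, which Lemma \ref{holonomy} excludes. Hence $\Delta^h\psi_{e_1}=\psi_{e_0}>0$ on $\Sigma$. The horizontal spaces along $\PP(F_1^*)$ are tangent to it, so we can take for $\psi$ any smooth extension of $\psi_{e_1}$ to $\PP(N^*)$.

Set $\rho=|v|^2\exp(\eps\psi)$. For small $\eps>0$ the vertical block of $\ddb\log\rho$ is positive definite, and its Schur complement is $R_v+\eps(\ddb\psi)^{\rm hor}+O(\eps^2)$. This has positive trace on a fixed neighbourhood of $\Sigma$, and a positive eigenvalue on the compact complement of that neighbourhood.
\end{proof}

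\subsection{The leaf space of the flat part}

\begin{proof}[Proof of Theorem \ref{base}]
If $N=0$, then $T_B$ is Hermitian flat, so $c_1(B)=c_2(B)=0$ in real cohomology. By the theorems of Yau and Bieberbach, $B$ is a finite \'etale quotient of a torus. Suppose that $N$ has rank $s\ge1$.

Let $\tilde B$ be the universal cover, $\Gamma=\pi_1(B)$, and $k$ the rank of $F_0$. The projection $T_B\to F_0$ is a holomorphic $1$-form with values in a Hermitian flat bundle, so it is closed. In a parallel frame of $F_0$ on $\tilde B$ it is the differential of a holomorphic map $z:\tilde B\to\C^k$. The vector fields of the frame are bounded, hence complete. Their brackets lie in $F_0\cap\ker dz=0$. So they generate an action of $\C^k$ for which $z$ is equivariant, and $\tilde B\simeq\C^k\times Y$. The manifold $Y$ is the leaf space of $F_0$ on $\tilde B$, so $\Gamma$ acts on it.

Take $\tilde M=M\times_B\tilde B$, $X=(\tilde M\times Y)/\Gamma$ and $\gamma=-p^*\omega$. The graph of $\tilde M\to Y$ descends to a section $D$ of $p$, with normal bundle $\pi^*N$. We are in the situation of Section \ref{sec-ham}, with $d=n$ and $\dim X=n+s$.

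Local coordinates $(x,w)$ with $p(x,w)=x$ and $D=\{w=0\}$ identify $X$ near $D$ with $\pi^*N$, locally over $M$. Patching these identifications by a partition of unity on $M$, we obtain a smooth map $j$ from a neighbourhood of $D$ to $\pi^*N$, of the form $j(x,w)=(x,w+O(|w|^2))$. By Proposition \ref{finsler} and compactness, there is a $C>0$ such that $C\,\ddb\log\rho-\omega$ has at least $s$ positive eigenvalues everywhere on $\PP(\pi^*N^*)$. Near $D$ put
$$\Phi=C\,(\log\rho+\rho^{1/4})\circ j,$$
and extend $\Phi$ smoothly to $X\setminus D$ so that it vanishes outside a compact subset of $X$. It satisfies conditions (i) and (ii) of Theorem \ref{index}.

Pull back by the dilation $(x,w)\mapsto(x,tw)$ with $t>0$ small. Along $\{\rho=1\}$ the form $\gamma+\ddb\Phi$ becomes
$$(C\,\ddb\log\rho-\omega)+Ct^{1/2}\,\ddb\rho^{1/4}+O(t).$$
Choose an $s$-dimensional positive subspace for the first term on $\PP(\pi^*N^*)$. Its preimage in the tangent space of $\pi^*N$ has dimension $s+1$. On this preimage the first term is semipositive, and
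$$\ddb\rho^{1/4}=\rho^{1/4}\Big(\tfrac14\,\ddb\log\rho+\tfrac1{16}\,i\partial\log\rho\wedge\bar\partial\log\rho\Big)$$
is positive definite. By compactness the choices can be made so that this positivity is uniform, and then it dominates the term $O(t)$. So $\gamma+\ddb\Phi$ has at least $s+1$ positive eigenvalues, and hence index at most $n-1$, on a punctured neighbourhood of $D$. Outside this neighbourhood $d\Phi$ is bounded. This contradicts Theorem \ref{index}.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{structure}]
Parts (a) and (b) are Theorems \ref{free} and \ref{nefbig}. Let $\pi:M\to B$ be the submersion of Proposition \ref{quotient}. A compact K\"ahler manifold that is not uniruled has pseudoeffective canonical bundle \cite[Thm.~1.1]{Ou25}. So by Theorem \ref{base} there is a finite \'etale cover $B'\to B$ by a torus, and $M'=M\times_BB'\to B'$ satisfies (c).

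The manifold $Z_{M'}$ is weakly pseudoconvex. If the fibres are homogeneous, they are rational homogeneous, and $T_{M'}$ is nef by Proposition \ref{flat}. Then $T_M$ is nef as well, which proves (d).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (a). By Theorem \ref{JL} the fibres in Theorem \ref{structure}(c) are homogeneous, so $T_M$ is nef by Theorem \ref{structure}(d).

M\"uller \cite[Thm.~0.2]{Mul22} proves that (c) implies (b), provided that Fano manifolds with nef tangent bundle have big tangent bundle. This holds because they are rational homogeneous by Theorem \ref{JL}. Finally, (b) clearly implies (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In both cases $Z_M$ is weakly pseudoconvex, and we keep the notation of the proof of Theorem \ref{structure}. It suffices to show that $b_1(M')=0$. Indeed, $B$ is then a point, so $M$ is rationally connected with only free rational curves, and Theorem \ref{JL} applies.

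In case (b) the vanishing is clear. In case (a), the bundle $T_M$ is big by \cite[Prop.~4.2]{GW20} and nef by Theorem \ref{main}. The positivity of Schur polynomials of nef bundles \cite[Thm.~2.5]{DPS94} gives $c_1(M)^n\ge\zeta_M^{2n-1}>0$. So $-K_{M'}$ is nef and big, and $H^1(M',\sO_{M'})=0$ by Kawamata--Viehweg vanishing.
\end{proof}

\end{document}
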